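\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\AH}{\operatorname{AH}}
\newcommand{\AHbar}{\operatorname{A\overline{H}}}
\newcommand{\AI}{\operatorname{A\mathcal{I}}}
\newcommand{\AIbar}{\operatorname{A\overline{\mathcal{I}}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\dd}{\hat d}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Compact moduli spaces of unmarked Kleinian groups]{Compact moduli spaces of unmarked Kleinian groups in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finitely generated, torsion-free, non-elementary discrete group of isometries of a rank one symmetric space $X$. We enlarge the moduli space of unmarked $X$-manifolds with fundamental group $G$ by adding nodal representations, and prove that the resulting space is compact. For surface groups acting on ${\bf H}^3$ this is a theorem of Canary and Storm. We do not assume that $G$ is freely indecomposable or finitely presented. As a consequence, Thurston's theorem that only windows break holds for one-ended word hyperbolic groups in every dimension.
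\end{abstract}

\maketitle

\section*{}
\setcounter{section}{1}

Canary and Storm showed that the space of unmarked hyperbolic $3$-manifolds homotopy equivalent to a surface, although badly separated, has an analogue of the Deligne-Mumford compactification. Once one adds the manifolds obtained by pinching multicurves to cusps, every sequence has a convergent subsequence \cite[Thm.~6.1]{CS1}. Their proof rests on theorems of Thurston \cite{Th2} and Canary-Minsky-Taylor \cite{CMT} about surfaces in $3$-manifolds. Here we show that neither surfaces nor dimension three are needed.

Let $X$ be a real, complex, quaternionic or octonionic hyperbolic space, and let $G$ be the fundamental group of a complete manifold modelled on $X$. We ask only that $G$ be finitely generated and not virtually nilpotent. Roughly, a nodal representation of $G$ is a splitting of $G$, together with discrete faithful representations of the vertex groups in which the edge groups are parabolic or trivial. Our main result, Theorem \ref{main}, is that \emph{the space of nodal representations modulo $\Out(G)$ is compact}. Thus any sequence of discrete faithful representations has a subsequence which, after re-marking, converges on the non-elementary vertex groups of a single splitting, pinches the edge groups, and sends to infinity the length of every element not conjugate into a vertex group. In dimension three, compressible boundary is allowed. The statement is false in higher rank.

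The argument of \cite{CS1} does not extend directly even to other $3$-manifolds, whose moduli spaces were studied in \cite{CS2}. When the boundary is incompressible, one can still re-mark a sequence so that it converges off a system of pinched annuli \cite[Thm.~5.5]{CMT}. However, Thurston's description \cite{Th3} of the subgroups on which a sequence converges fails in this generality. Ohshika \cite{Oh} gave a counterexample and a corrected statement, and for sequences of such $3$-manifolds our theorem is close to a combination of \cite{CMT} and \cite{Oh}. In higher dimensions the deformation space is known to be compact when $G$ is finitely presented and does not split over a virtually nilpotent group; see \cite[Thm.~10.1]{Bel}. We know of no earlier result of Deligne-Mumford type in higher dimensions.

In place of pleated surfaces we use a presentation complex for $G$. Adapting an argument of Delzant \cite{Del}, we show that a freely indecomposable group always has a marking of bounded length outside the thin part (Theorem \ref{bounded}). Such markings degenerate only along a simplicial tree of thin parts. The free factors are then joined by a graph of almost minimal length. The application to windows is Corollary \ref{windows}.

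\section{Preliminaries}

Throughout, $X$ is a rank one symmetric space of noncompact type, scaled to have curvature at most $-1$, and ${\bf G}$ is a finite index subgroup of its isometry group. The group $G$ is finitely generated, torsion-free, and isomorphic to a discrete subgroup of ${\bf G}$. A subgroup is \emph{elementary} if it is virtually nilpotent (possibly trivial). We assume that $G$ is not elementary.

We recall some standard facts \cite{Bo1,Bo2}. Every nontrivial element of $G$ lies in a unique maximal elementary subgroup, and these subgroups are finitely generated and malnormal. In a discrete faithful representation, a nontrivial elementary subgroup is either parabolic, or cyclic and loxodromic. There is a Margulis constant $\mu>0$ such that the elements of a discrete group moving a given point less than $\mu$ generate an elementary group.

Let $H\le G$ be finitely generated and non-elementary. The discrete faithful representations form a closed subset of $\operatorname{Hom}(H,{\bf G})$ \cite[Lem.~1.1]{GM}, on which ${\bf G}$ acts properly by conjugation. The quotient $\AH(H)$ is therefore locally compact, Hausdorff and second countable. Translation lengths are continuous functions on it.

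Fix a finite, possibly empty, set $\PP$ of non-conjugate maximal elementary subgroups of $G$. Let $\AH(G,\PP)\subseteq\AH(G)$ be the subset where the members of $\PP$ are parabolic. Let $\Aut(G,\PP)$ be the group of automorphisms which agree with an inner automorphism on each member of $\PP$, and let $\Out(G,\PP)$ be its image in $\Out(G)$. To \emph{re-mark} is to precompose with an element of $\Aut(G,\PP)$. The moduli space is
\[ \AI(G,\PP)=\AH(G,\PP)/\Out(G,\PP). \]

A \emph{splitting} is an action on a simplicial tree, without inversions and with finite quotient. Suppose a finitely generated group acts on a tree without inversions and fixes no vertex. Then some element fixes no vertex, and there is a unique minimal invariant subtree, which is a splitting \cite{Se}. In a splitting of $G$ with elementary edge stabilizers, the vertex stabilizers are finitely generated.

A \emph{free factor system} is the set of conjugacy classes of the nontrivial groups $H_j$ in a decomposition
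\[ G=H_1*\dots*H_k*F,\]
where $F$ is free and each member of $\PP$ is conjugate into some $H_j$. Its \emph{complexity} is $k+2\operatorname{rank}F$, which strictly drops when the system is enlarged. Each $H_j$ inherits a peripheral structure from $\PP$, and its re-markings extend to $G$. A group is \emph{freely indecomposable relative to} a set $\QQ$ of subgroups if it fixes a vertex in every splitting with trivial edge stabilizers in which the members of $\QQ$ fix vertices. By the relative Grushko theorem (see \cite{GL}), there is a smallest free factor system, and its members are freely indecomposable relative to their peripheral structures. Its uniqueness implies that there are finitely many free factor systems up to $\Aut(G,\PP)$.

\section{The augmented deformation space}

The multicurves of \cite{CS1} will be replaced by splittings.

\begin{defn}\label{nodal}
A \emph{nodal representation} $z$ of $(G,\PP)$ consists of a splitting $T$ of $G$ with elementary edge stabilizers, an equivariant choice of $\rho_v\in\AH(G_v)$ for each vertex $v$ with non-elementary stabilizer, and a class function $\ell:G\to[0,\infty]$. We require that $\ell(g^m)=|m|\ell(g)$ for $m\neq0$, and that:
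\begin{enumerate}
\item $\ell(g)=\infty$ if and only if $g$ fixes no vertex of $T$.
\item On a non-elementary $G_v$, the function $\ell$ is the translation length of $\rho_v$.
\item $\ell$ vanishes on edge stabilizers, on members of $\PP$, and on non-cyclic elementary subgroups.
\end{enumerate}
An edge with trivial stabilizer is called a \emph{handle}.
\end{defn}

Let $H\le G$ be finitely generated and non-elementary. If $H$ fixes a vertex $v$, which is then unique, set $z|_H=\rho_v|_H$. Otherwise set $z|_H=\infty$. Writing $\AH(H)^+$ for the one-point compactification, we obtain a point
\[ \big((z|_H)_H,\ell\big)\ \in\ \mathcal{X}=\prod_H\AH(H)^+\times[0,\infty]^G . \]
The space $\mathcal X$ is compact and metrizable. The \emph{augmented deformation space} $\AHbar(G,\PP)$ is the subspace formed by these points. Re-marking acts on it by homeomorphisms, inner automorphisms act trivially, and we define
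\[ \AIbar(G,\PP)=\AHbar(G,\PP)/\Out(G,\PP). \]
The condition $z|_G\ne\infty$ identifies $\AH(G,\PP)$ with an open subset of $\AHbar(G,\PP)$. We check in Proposition \ref{surfaces} that for surface groups this is the space of \cite{CS1}.

\section{Nodal spaces and their thin parts}

In this section $z$ is a nodal representation without handles. We build a space $Z$ on which it acts. For a point of $\AH(G,\PP)$, this will be $X$ together with its parabolic fixed points.

Take a copy $X_v$ of $X$ for each vertex with non-elementary stabilizer. The $\rho_v$ induce an action of $G$ on their disjoint union. Add one point, called a \emph{node}, for each maximal elementary subgroup $P$ on which $\ell$ vanishes. Whenever $P\cap G_v$ is nontrivial, attach this node to $X_v$ at the parabolic fixed point of $P\cap G_v$. Let $Z$ be the result.

The incidence graph of the nodes and the spaces $X_v$ is a tree. Indeed, such a $P$ fixes a vertex of $T$, so the fixed sets of its nontrivial elements have a subtree as their union. Each edge and each elementary vertex of $T$ lies in exactly one of these subtrees. The incidence graph is obtained by replacing each subtree with the cone on its non-elementary vertices. (This is the tree of cylinders of \cite{GL}, with some leaves added.)

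The distance $d$ on $Z$ is the usual one within each $X_v$, and is infinite between all other pairs of distinct points. Any two points are nevertheless joined by a unique \emph{geodesic} $[x,y]$, which is a finite chain of segments, rays and lines passing through the intervening nodes.

Each side of a geodesic triangle can be cut at one point, its \emph{inner end}, into two \emph{legs}, with the following property.
\begin{itemize}
\item[$(*)$] The two legs at a corner correspond isometrically, and a point at distance $s\in[0,\infty]$ from the inner end is within $2e^{-s}$ of its partner.
\end{itemize}
To see this, take the median of the three corners in the incidence tree. If it is a node, cut there, and partner legs coincide. If it is some $X_v$, the triangle meets $X_v$ in a possibly ideal triangle, where $(*)$ follows by comparison with ${\bf H}^2$. Outside $X_v$ partner legs coincide.

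Fix $0<\eps\le\min\{1,\mu/10\}$. A \emph{weight} is a $G$-invariant function $u:Z\to[0,1]$ which is $1/\eps$-Lipschitz and eventually vanishes along each ray tending to a node. Set
\[ d_u(x,y)=\int_{[x,y]}u<\infty,\qquad (y|y')_x=\tfrac12\big(d_u(x,y)+d_u(x,y')-d_u(y,y')\big). \]

\begin{lem}\label{weights}
There is a constant $\delta$, depending only on $\eps$, such that the following hold for every weight.
\begin{enumerate}
\item The product $(y|y')_x$ is within $\delta$ of the $u$-length of either leg at $x$ of the triangle $xyy'$. The triangle inequality holds for $d_u$ up to an error $\delta$, and
\[ (y|y'')_x\ge\min\{(y|y')_x,(y'|y'')_x\}-\delta. \]
\item Suppose $g\in G$, $k\geq 1$ and $(x_i)_{i\in{\bf Z}}$ satisfy $x_{i+k}=gx_i$, $d_u(x_i,x_{i+1})\ge L$ and $(x_{i-1}|x_{i+1})_{x_i}\le A$ for all $i$. Then $\ell(g)\ge L-2A-2\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
By $(*)$, corresponding parts of partner legs have $u$-lengths differing by at most $2/\eps$. This gives the first two claims of (1). For the third, take the shorter of the two legs at $x$ lying on $[x,y']$ in the triangles $xyy'$ and $xy'y''$. It is matched with initial segments of $[x,y]$ and $[x,y'']$ which have almost the same $u$-length and end within distance $4$ of each other. Now apply the triangle inequality to a path from $y$ to $y''$ through these two endpoints.

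For (2) we may assume $L>2A+2\delta$. We claim that $(x_0|x_{i+1})_{x_i}\le A+\delta$ for $i\geq1$. If this holds for $i-1$, then $(x_0|x_{i-1})_{x_i}\ge L-A-\delta>A+\delta$, and the claim for $i$ follows from (1). Hence $d_u(x_0,g^mx_0)\ge m(L-2A-2\delta)$ for all $m\ge1$. If $\ell(g)$ is finite, then $g$ fixes a node or has translation length $\ell(g)$ on some $X_v$. In either case $\limsup d_u(x_0,g^mx_0)/m\le\ell(g)$.
\end{proof}

For a maximal elementary subgroup $P$, let $U_P\subset Z$ be the set of points moved at most $\eps$ by some nontrivial element of $P$. By the Margulis lemma, no point is within $2\eps$ of two different sets $U_P$. Let $U$ be their union. A point is \emph{thick} if it is at distance at least $2\eps$ from $U$. Our principal weight is
\[ w(x)=\min\big\{1,\ \max\{0,\ d(x,U)/\eps-1\}\big\}. \]
It vanishes within $\eps$ of $U$ and equals $1$ at thick points. We write $\dd$ for $d_w$. This is a variant of Farb's electric distance \cite{Fa}.

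\begin{lem}\label{thin}
There are functions $C$ and $N$, depending only on $\eps$, with these properties.
\begin{enumerate}
\item If $x$ and $y$ are within $R$ of $U_P$, then $[x,y]$ lies within $\eps$ of $U_P$ except for a subset of length at most $C(R)$. In particular $\dd(x,y)\le C(R)$, and a geodesic with no thick point has $w$-length at most $C(2\eps)$.
\item If $\dd(x,y)\le D$, then $[x,y]$ is a concatenation of at most $N(D)$ geodesics, each of which has length at most $2\eps$ or lies within $2\eps$ of a single $U_P$.
\end{enumerate}
\end{lem}

\begin{proof}
Displacement does not increase as one moves straight toward an axis or a parabolic fixed point. So two points of $U_P$ are joined inside $U_P$ by at most three geodesics, passing through the node or along the axis of $P$. Thus $[x,y]$ is a side of a polygon with at most six sides, the others lying in $U_P$ or having length at most $R$. Triangulate the polygon and apply $(*)$ to obtain the first claim. A geodesic with no thick point is covered by the disjoint open $2\eps$-neighborhoods of the $U_P$, so it lies in one of them. This proves (1).

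For (2), choose a maximal $\eps$-separated set of thick points on $[x,y]$. Since $w\ge1/2$ within $\eps/2$ of a thick point, there are at most $4D/\eps+1$ of them. The rest of $[x,y]$, outside their $\eps$-neighborhoods, has no thick points.
\end{proof}

\section{Bounded markings}

The next theorem does the work of the bounded diameter lemma for pleated surfaces.

\begin{thm}\label{bounded}
Let $H\le G$ be a non-elementary subgroup with a finite generating set $\Sigma$. Suppose $H$ is freely indecomposable relative to a finite set $\QQ$ of nontrivial elementary subgroups. Then there is a constant $D$ with the following property. For every nodal representation $z$ of $G$ without handles whose length function vanishes on the members of $\QQ$, there exist $\phi\in\Aut(H,\QQ)$ and $x\in Z$ such that
\[ \dd(x,\phi(\sigma)x)\le D\quad\text{for all }\sigma\in\Sigma. \]
\end{thm}

\begin{proof}
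A free product of linear groups in characteristic zero is linear \cite{Ni}, so $H*{\bf Z}$ is linear. By the Hilbert basis theorem there is a finitely presented group $\hat H$ with an epimorphism $q:\hat H\to H$ through which every homomorphism $\hat H\to H*{\bf Z}$ factors. Choose a finite simplicial $2$-complex $K$ with fundamental group $\hat H$. We arrange that it contains disjoint connected subgraphs $K_Q$, for $Q\in\QQ$, with $q(\pi_1K_Q)$ conjugate to $Q$. Let $t$ be the number of triangles of $K$, and let $\tilde K$ be the cover with deck group $H$. None of this depends on $z$.

Given $z$, choose an equivariant map $f$ from the vertices of $\tilde K$ to $Z$. We require that it send each component of the preimage of $K_Q$ to the node fixed by its stabilizer. Each triangle of $\tilde K$ now determines a geodesic triangle in $Z$. There are $3t$ orbits of corners. At each corner, name the two legs $\alpha$ and $\beta$, equivariantly.

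\smallskip\noindent
\emph{Markers.} Put $r_0=1000^{-9t^2-1}\eps$, and choose $s_0$ with $100te^{-s_0}<r_0^2$. At each corner, travel along $\alpha$ from its inner end. Call the first thick point at $\dd$-distance at least $s_0$, if there is one, the \emph{candidate} of that corner. By Lemma \ref{thin}, we reach the candidate, or the corner if there is no candidate, within $\dd$-distance $s_0+C(2\eps)$.

There are at most $3t$ orbits of candidates. So for some $r=1000^{-i}\eps$ with $1\le i\le 9t^2+1$, no distance between two of these orbits lies in $[r,100r]$. Being at distance less than $r$ is then an equivalence relation on the orbits. Choose one orbit from each class, and call the points of the chosen orbits \emph{centers}. Centers are thick and $100r$-separated, and every candidate is at distance less than $r$ from a center.

Consider a corner, and a center $m$ within $3r$ of a point of $\alpha$ at finite distance $s\ge s_0-1$ from the inner end. By $(*)$,
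\[ |d(m,\alpha)-d(m,\beta)|\le 2e^{1-s}. \]
The values of $s$ for distinct centers differ by at least $r$. Summing over these centers and over the $3t$ orbits of corners, the intervals between $d(m,\alpha)$ and $d(m,\beta)$ have total length at most $100te^{-s_0}/r<r$. Choose $r'\in[r,2r]$ outside all of them. The open balls of radius $r'$ about the centers are the \emph{markers}.

Suppose a corner has a candidate, and let $B$ be the marker containing it. The choice of $r'$ ensures that, from $B$ to the corner, $\alpha$ and $\beta$ meet the same markers. They do so in the same order, because there the legs are within $r$ of each other and the centers are $100r$-separated. We also note that $w\ge1/2$ within $3r$ of a center, so a geodesic of $w$-length $L$ meets at most $2L/r+1$ markers.

\smallskip\noindent
\emph{Folding.} Subdivide each edge of $\tilde K$, inserting one new vertex for each marker met by its geodesic, in order. Extend $f$ by sending each new vertex to the center of its marker. At a corner with a candidate, the two edge paths from the corner to the new vertices corresponding to $B$ have the same sequence of $f$-values. Identify these two paths, at all such corners.

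The map $f$ descends to the vertices of the quotient graph. No old vertex is identified with another vertex, and centers have trivial stabilizers. Since $H$ is torsion-free, it acts freely and without inversions on the quotient graph. What remains of the boundary of each triangle is a closed edge path, and we attach a polygon along it. Dividing by $H$ gives a finite complex $K'$ with $t$ polygons, and homomorphisms
\[ \hat H\xrightarrow{\ \kappa\ }\pi_1K'\xrightarrow{\ \lambda\ }H,\qquad\lambda\kappa=q. \]
The identifications are a sequence of folds of edges with a common initial vertex, so $\kappa$ is onto. The graphs $K_Q$ meet no markers and embed in $K'$.

Each polygon comes from three geodesics whose $w$-lengths are bounded in terms of $s_0$ and $\eps$. So the number of its sides, and the $\dd$-distance between the $f$-images of the ends of each side, are bounded independently of $z$. Let $K''\subseteq K'$ be the union of the closed polygons and the graphs $K_Q$. There are only finitely many possibilities for the complex $K''$ together with the embeddings of the $K_Q$.

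\smallskip\noindent
\emph{The marking.} Write $\pi_1K'=L_1*\dots*L_p*F$, where the $L_i$ are the fundamental groups of the components of $K''$ and $F$ is free. The abstract free product
\[ \bar L=\lambda(L_1)*\dots*\lambda(L_p)*F \]
embeds in $H*{\bf Z}$. So the epimorphism $\hat H\to\bar L$ factors through an epimorphism $H\to\bar L$, whose composition with the natural map $\bar L\to H$ is the identity. Hence $\bar L\cong H$, and each member of $\QQ$ is conjugate into some $\lambda(L_i)$. By free indecomposability, $F$ is trivial and one component $K_1$ of $K''$, with fundamental group $L_1$ say, has $\lambda(L_1)=H$. The other components have trivial image, so $K_1$ contains every $K_Q$.

Any homomorphism $L_1\to H$ extends to $\pi_1K'$. By the choice of $\hat H$, the extension kills $\kappa(\ker q)=\ker\lambda$. Therefore the kernel of $\lambda|_{L_1}$ is the intersection of the kernels of all homomorphisms $L_1\to H$, and it depends only on $K_1$.

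For each of the finitely many types of $(K_1,\{K_Q\})$ that occur, fix one occurrence $\lambda_0:L_1\to H$, and fix based edge loops in $K_1$ which $\lambda_0$ sends to the elements of $\Sigma$. Any other $\lambda$ of this type has the same kernel, so $\lambda=\phi\lambda_0$ for some $\phi\in\Aut(H)$. On $\pi_1K_Q$ both maps are conjugate to $q$, so $\phi\in\Aut(H,\QQ)$. Each $\phi(\sigma)$ is represented by one of our fixed edge loops. The triangle inequality now bounds $\dd(x,\phi(\sigma)x)$, where $x$ is the $f$-image of the lifted base vertex.
\end{proof}

\begin{cor}\label{loops}
Suppose $G$ is freely indecomposable relative to $\PP$. Given a finite generating set $\Sigma$ and $\eta>0$, there is a constant $D$ such that every $\rho\in\AH(G,\PP)$ can be re-marked so that, at some basepoint of $X/\rho(G)$, each element of $\Sigma$ is a geodesic loop with length at most $D$ outside the $\eta$-thin part.
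\end{cor}

\begin{proof}
Take $\eps\le\eta/10$, so that $w=1$ outside the $\eta$-thin part. If the point $x$ is the node of $P$, replace it by another point of $U_P$.
\end{proof}

\medskip\noindent
{\bf Historical Remarks.} Folding a presentation complex down to a bounded core is Delzant's method \cite{Del} for counting one-ended subgroups of a hyperbolic group. Dahmani \cite{Da} extended it to relatively hyperbolic groups. Both use versions of the canonical representatives of Rips and Sela \cite{RS}, for which our markers are a substitute. Groves, Hull and Liang \cite{GHL} study homomorphisms to $3$-manifold groups by applying the shortening argument to collapsed spaces. In the non-divergent case they construct a simplicial tree, to which the forest in the next section is closely related. See also Liang's work on Fuchsian targets \cite{Li}. Graphs of minimal length, as in Step 4 below, have been used to study generating sets by White \cite{Wh} and Souto \cite{So}; compare also Kapovich-Weidmann \cite{KW}.

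\section{Compactness of the augmented moduli space}

\begin{thm}\label{main}
Every sequence in $\AHbar(G,\PP)$ has a subsequence which converges in $\AHbar(G,\PP)$ after re-marking. Consequently $\AIbar(G,\PP)$ is sequentially compact and compact.
\end{thm}

In particular the closure of $\AI(G,\PP)$ is a compact space in which $\AI(G,\PP)$ is open and dense. Compactness follows from sequential compactness because $\AIbar(G,\PP)$ is second countable.

Fix a nonprincipal ultrafilter on ${\bf N}$. For the rest of this section, limits, bounds and assertions about $n$ are understood along this ultrafilter. A sequence $\{z_n\}$, with length functions $\ell_n$, then has a limit in $\mathcal X$, which is also the limit of a subsequence. This limit is a nodal representation provided there is a splitting $T$ of $G$ with elementary edge stabilizers such that:
\begin{itemize}
\item[(a)] $\ell_n(g)\to\infty$ if and only if $g$ fixes no vertex of $T$.
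\item[(b)] $z_n|_{G_v}$ converges in $\AH(G_v)$ whenever $G_v$ is non-elementary.
\item[(c)] $\ell_n\to0$ pointwise on each edge stabilizer.
\end{itemize}
Indeed, a finitely generated non-elementary $H$ fixing no vertex contains an element fixing no vertex, so (a) gives $z_n|_H\to\infty$.

Suppose the $z_n$ have no handles, and let $Z_n$ be their nodal spaces. A \emph{site} is a sequence of points $x_n\in Z_n$, where two sequences are identified if $d(x_n,y_n)$ is bounded. A \emph{neck} is a sequence of nonempty sets $U_{P_n}\subset Z_n$, where two sequences are identified if they agree along the ultrafilter. Let $\FF$ be the graph joining a site to a neck when $d(x_n,U_{P_n})$ is bounded.

The group $G$ acts on $\FF$. Re-marking the $z_n$ changes the action but not the graph. If a neck has nontrivial stabilizer, then $P_n$ is a constant subgroup $P$ and the stabilizer is $P$. In particular edge stabilizers are elementary. If $g$ fixes a site or a neck, then $\ell_n(g)$ is bounded.

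\begin{lem}\label{forest}
The graph $\FF$ is a forest. Two sites lie in the same component if and only if $\dd(x_n,y_n)$ is bounded. If $g$ preserves a component and fixes no vertex of it, then $\ell_n(g)\to\infty$.
\end{lem}

\begin{proof}
The second claim follows from the two parts of Lemma \ref{thin}.

Consider a path without backtracking through consecutive sites $x,y,y'$, with intervening necks $(U_{P_n})$ and $(U_{Q_n})$. Then $d(x_n,y_n)\to\infty$. We claim the legs at $y_n$ of the triangle $x_ny_ny'_n$ have bounded length. Otherwise Lemma \ref{thin}(1) and $(*)$ give a point within $\eps$ of $U_{P_n}$ whose partner is within $\eps$ both of it and of $U_{Q_n}$. This is impossible since $P_n\neq Q_n$.

Now suppose that $g$ shifts a bi-infinite path without backtracking along itself. We allow $g=1$ and a path winding around a cycle. Choose representatives of its sites $g$-periodically. In $Z_n$, use the weight $u=\min\{1,d(\cdot,W)\}$, where $W$ is the set of points moved at most $\eta_n$ by a nontrivial element. As $\eta_n$ decreases to $0$, this weight increases to $1$ away from the nodes. So we can choose $\eta_n$ small enough that the $d_u$-distances between consecutive sites tend to infinity. The Gromov products at the sites are bounded by the previous paragraph. Lemma \ref{weights}(2) gives $\ell_n(g)\to\infty$. This excludes cycles and proves the last claim.
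\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\{z_n\}$ be a sequence of nodal representations. We will re-mark it so that (a), (b) and (c) hold.

\smallskip\noindent
\emph{Step 1: removing the handles.} Collapse all edges other than handles in the tree of $z_n$. The nontrivial vertex stabilizers form a free factor system, and after re-marking we may assume it does not depend on $n$. Elements not conjugate into the system have infinite length for all $n$. On each non-elementary member $A$ of the system, $z_n$ restricts to a nodal representation without handles.

Suppose each such $A$ can be re-marked so that it has a splitting satisfying (a)--(c). Let each elementary member act on a point, unless it is cyclic with lengths tending to infinity, in which case let it act freely on a line. Refining a free splitting for the system by these trees gives the required splitting of $G$. So we may assume that the $z_n$ have no handles.

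\smallskip\noindent
\emph{Step 2: choosing the marking.} Call a finitely generated subgroup \emph{anchored} if it preserves a component of $\FF$. By Lemma \ref{forest}, this means that its generators move some sequence of points a bounded $\dd$-distance. An elementary member of the smallest free factor system is non-cyclic or peripheral, so it fixes a node and is anchored. By Theorem \ref{bounded}, we can re-mark so that the non-elementary members are anchored as well.

Among all re-markings and all free factor systems $H_1,\dots,H_k$ whose members are anchored, consider those of least complexity. Let $T_j$ be a minimal $H_j$-invariant subtree of a component preserved by $H_j$, taken to be a point if $H_j$ fixes a vertex there. Subject to least complexity, choose everything so that the total number of edges in the graphs $T_j/H_j$ is least. By Lemma \ref{forest}, any member of $\PP$ conjugated into $H_j$ fixes a vertex of $T_j$.

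\smallskip\noindent
\emph{Step 3: the edge groups are pinched.} Suppose that $\ell_n$ does not tend to $0$ on the stabilizer of some edge of $T_j$. The neck $\nu$ of this edge then has stabilizer $P=\langle c\rangle$, with $0<\lim\ell_n(c)\le\eps$. Free factors are malnormal, so $P\le H_j$. Since $\ell_n(c)$ is bounded below, $U_P$ lies within a bounded distance of the axis of $c$. Hence $P$ fixes every edge at $\nu$, and distinct edges at $\nu$ lie in distinct orbits. By minimality of $T_j$, the neck $\nu$ has two neighbors $y,y'$ in $T_j$. Choose integers $m_n$ so that $d(y_n,c^{m_n}y'_n)$ is bounded.

Define $\theta_n$ from the vertices of $T_j$ to $H_j$ as follows. Put $\theta_n(\nu)=1$, let
\[ \theta_n(hy')=\theta_n(h\nu)\,hc^{m_n}h^{-1}\qquad(h\in H_j), \]
and give $\theta_n$ equal values at the two ends of every other edge. Then $\tau_n(h)=\theta_n(h\nu)h$ is the Dehn twist of $H_j$ by $c^{m_n}$ about the edge $\nu y'$. It is a conjugation on each vertex stabilizer. Extended by the identity on the other free factors, it therefore lies in $\Aut(G,\PP)$.

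For each vertex $v=(v_n)$ of $T_j$, set $\Theta(v)=(\theta_n(v)v_n)$. Since $\theta_n(hv)h=\tau_n(h)\theta_n(v)$, the map $\Theta:T_j\to\FF$ is equivariant for the action re-marked by $\tau_n$. It takes edges to edges, and it identifies $\nu y$ with $\nu y'$. So after re-marking, $H_j$ is still anchored and preserves a subtree with fewer orbits of edges. This contradicts Step 2. Hence $\ell_n\to0$ on all edge stabilizers of the $T_j$.

\smallskip\noindent
\emph{Step 4: separating the free factors.} We show that, after one more re-marking, $\ell_n(g)\to\infty$ whenever $g$ is not conjugate into any $H_j$. Choose a site $(x_{j,n})$ in the component containing $T_j$. Gromov products now refer to $\dd$.

A \emph{carrier} for $z_n$ is a splitting $Y$ of $G$ with trivial edge stabilizers, together with an equivariant map $f$ from its oriented edges to $Z_n$, subject to two conditions.
\begin{itemize}
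\item The nontrivial vertex stabilizers are the conjugates of the $H_j$. The edges leaving the vertex fixed by $H_j$ are mapped into $H_jx_{j,n}$.
\item A vertex with trivial stabilizer has valence at least three, and the edges leaving it have a common image.
\end{itemize}
One should think of $e$ as the geodesic from $f(e)$ to $f(\bar e)$. The \emph{length} of the carrier is the sum of $\dd(f(e),f(\bar e))$ over the orbits of unoriented edges.

We will modify carriers by \emph{slides}, in which the initial point of an edge is moved equivariantly along a path containing no translate of that edge. Slides preserve the nontrivial vertex stabilizers. If a slide leaves a vertex of valence two with trivial stabilizer, we erase that vertex at a cost of at most $\delta$.

For each $n$ choose a carrier whose length is within $1$ of the infimum. There are finitely many possible quotient graphs, so we may assume the graph is constant. Each of its oriented edges leaving the $j$th vertex has a lift which leaves the vertex fixed by $H_j$ and has image $x_{j,n}$. Using these lifts, identify $G$ with the fundamental group of a fixed graph of groups. Two such identifications differ by an automorphism which is a conjugation on each $H_j$, and re-marking by these automorphisms does not disturb Steps 2 and 3. So we may assume that the carriers are $(Y,f_n)$ with $Y$ fixed, and that $\dd(f_n(e),f_n(e'))$ is bounded whenever $e$ and $e'$ leave the same vertex.

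Call an edge \emph{long} if $\dd(f_n(e),f_n(\bar e))\to\infty$, and collapse the other edges to obtain a tree $Y'$. The vertex stabilizers of $Y'$ are anchored. The nontrivial ones form a free factor system containing the $H_j$, so by least complexity they are exactly the conjugates of the $H_j$.

Let $e\ne e'$ be long edges leaving the same vertex of $Y'$. Dropping the index $n$, write $a=f(e)$, $b=f(\bar e)$, $a'=f(e')$ and $b'=f(\bar e')$, so that $\dd(a,a')$ is bounded. We claim that $(b|b')_a$ is bounded. Suppose instead that it tends to infinity. We will shorten the carrier by more than $1$.

First suppose that $e'\notin Ge$. Fix a large number $R$, and choose $p\in[a,b]$ with $\dd(a,p)=R$. Subdivide $e$ by a new vertex with image $p$, which does not change the length. If $e'$ is a translate of $\bar e$, this also subdivides $e'$. In that case replace $e'$ by its initial piece and $b'$ by the image of the far end of that piece; we still have $(b|b')_a\to\infty$. By Lemma \ref{weights}(1), $(p|b')_a\ge R-\delta$, so
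\[ \dd(p,b')\le\dd(a,b')-R+2\delta\le\dd(a',b')-R+O(1), \]
where the error does not depend on $R$. Slide the initial point of $e'$ along collapsed edges and the first piece of $e$ to the new vertex. This shortens the carrier by $R-O(1)$, a contradiction.

Now suppose that $e'=he$, where $h\neq1$ fixes the given vertex of $Y'$. Fix a large integer $m$. For $0\le i\le m$, the distance $\dd(a,h^ia)$ is bounded, and $(b|h^ib)_a\to\infty$ by Lemma \ref{weights}(1). By Lemma \ref{thin}(1), we can choose a thick point $p\in[a,b]$ such that
\[ \dd(a,p)\to\infty\quad\text{and}\quad(b|h^ib)_a-\dd(a,p)\to\infty\quad(0\le i\le m). \]
Apply $(*)$ to the triangle with corners $a,h^ia,h^ib$, and then to the one with corners $a,b,h^ib$. We find that $h^ip$ is within $o(1)$ of a point $p_i\in[a,b]$.

The $m+1$ points $h^ip$ are thick and $\eps$-separated. So if $p_i$ is the first of the corresponding points along $[a,b]$ and $p_{i'}$ is the last, then $\dd(p_i,p_{i'})\ge m\eps/4$. With $g=h^{i'-i}$ we obtain
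\[ \dd(ga,b)\le\dd(a,p_i)+\dd(p_{i'},b)+2\delta+o(1)\le\dd(a,b)-m\eps/4+2\delta+o(1). \]
Slide the initial point of $e$ along collapsed edges to its $g$-translate, giving it the image $ga$. For large $m$ this shortens the carrier by more than $1$. The claim follows.

If $g$ is not conjugate into any $H_j$, it has an axis in $Y'$, with consecutive edges $e_i$. The points $f_n(e_i)$ form a $g$-periodic chain. Consecutive distances tend to infinity, and the claim bounds the Gromov products. Lemma \ref{weights}(2) gives $\ell_n(g)\to\infty$.

\smallskip\noindent
\emph{Step 5: the limit.} Refine $Y'$ by the trees $T_j$ to obtain a splitting $T$ with elementary edge stabilizers. Condition (a) follows from Step 4 and Lemma \ref{forest}, and (c) is Step 3.

A non-elementary vertex stabilizer $G_v$ is finitely generated and fixes a site $(x_n)$. So $x_n$ lies in a copy of $X$ preserved by $G_v$, and each generator moves $x_n$ a bounded distance. After conjugating $x_n$ to a fixed basepoint, the representations $z_n|_{G_v}$ converge. The limit is discrete and faithful, which is (b).
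\end{proof}

\section{Surface groups and windows}

\begin{prop}\label{surfaces}
Let $S$ be a compact connected oriented hyperbolizable surface. Let $G=\pi_1(S)$, let $\PP$ consist of its boundary subgroups, and let ${\bf G}={\rm PSL}_2({\bf C})$. Then $\AHbar(G,\PP)$ is the space $\AHbar(S,\partial S)$ of \cite{CS1}.
\end{prop}

\begin{proof}
Passing to a minimal subtree does not change the point of $\mathcal X$ defined by a nodal representation. A minimal splitting of $G$ over cyclic or trivial groups, in which the boundary subgroups fix vertices, is dual to a system of disjoint simple closed curves \cite[Thm.~III.2.6]{MS}. By Definition \ref{nodal} these curves are parabolic, so the two spaces have the same points. In both topologies, a sequence converges exactly when its restrictions to the pieces of the limit converge and the length of every curve crossing the limiting multicurve tends to infinity.
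\end{proof}

The mapping class group is commensurable with $\Out(G,\PP)$, and Theorem \ref{main} passes to finite index subgroups. So Theorem \ref{main} contains the compactness theorem of \cite{CS1}, and for surface groups our space receives the embedding of the Deligne-Mumford compactification constructed there.

Thurston \cite{Th3} proved that, for a $3$-manifold with incompressible boundary, the representations of the pieces outside the window stay bounded throughout the deformation space. Here is an analogue in all dimensions. No re-marking appears in the conclusion.

\begin{cor}\label{windows}
Let $H\le G$ be finitely generated and non-elementary. Suppose that $H$ fixes a vertex in every splitting over elementary subgroups in which the members of $\PP$ and the non-cyclic elementary subgroups fix vertices. Suppose also that a finite index subgroup of $\Aut(G,\PP)$ acts on $H$ by conjugations in $G$. Then the restriction map $\AH(G,\PP)\to\AH(H)$ has relatively compact image.

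In particular, if $G$ is word hyperbolic and one-ended, then $\AH(G)$ has relatively compact image in $\AH(H)$ for each non-elementary rigid vertex group $H$ of its canonical cyclic JSJ splitting.
\end{cor}

\begin{proof}
Given a sequence $\{\rho_n\}$, pass to a subsequence for which $\rho_n\circ\phi_n$ converges to a nodal representation $z$. After passing to a further subsequence and re-marking by one fixed automorphism, the $\phi_n$ lie in the given finite index subgroup. The group $H$ fixes a vertex in the tree of $z$. So $\rho_n|_H=(\rho_n\circ\phi_n)|_H$ converges in $\AH(H)$.

Rigid vertex groups of a one-ended hyperbolic group fix a vertex in every cyclic splitting \cite{GL}. A finite index subgroup of $\Aut(G)$ acts on them by conjugations \cite{Sela,Le}. This gives the last statement.
\end{proof}

\section{Other settings}

Rank one is essential. Let $\rho$ be a Fuchsian representation of a closed surface group, and let $\psi$ be a pseudo-Anosov automorphism. The representations $(\rho,\rho\circ\psi^n)$ on ${\bf H}^2\times{\bf H}^2$ are discrete and faithful. Only finitely many conjugacy classes have $\rho$-length below a given bound, and their $\rho\circ\psi^n$-lengths tend to infinity. So the length of the shortest nontrivial element tends to infinity. Under any re-marking, condition (a) would then give a free action of a closed surface group on a tree, which is impossible.

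When $G$ is a free product, the algebraic topology is rather coarse. Conjugating one factor by long words in another can send lengths to infinity inside a single manifold, so even convex cocompact points need not be closed in $\AIbar(G,\PP)$. The markings in our proof satisfy more than convergence requires. By Step 2, no re-marking anchors a larger free factor system. By Step 4, each long edge is shortest in $\dd$, up to an error of $1$, among the arcs obtained by moving its ends by the adjacent vertex groups. We have not built this information into a finer topology.

Finally, we have treated only manifolds. Both the folding in Theorem \ref{bounded} and the second case of Step 4 use that $G$ is torsion-free, and we make no claim about orbifolds.

\end{document}
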